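\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Existence of biunitary connections on the graphs $\Gamma+n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finite connected bipartite graph, and let $\Gamma+n$ be obtained by attaching $n$ leaves to each even vertex, which raises the squared norm by $n$. We show that for all large $n$ the graph $\Gamma+n$ carries a finite-dimensional biunitary connection whose subfactor is irreducible, with principal graph $A_\infty$. We then determine the indices of commuting square subfactors modulo the integers. A real number $\theta$ has an integer translate which is such an index if and only if $\theta$ is a totally real algebraic integer larger than its other conjugates. In that case all large translates occur, for irreducible subfactors.
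\end{abstract}

\section{Introduction}

In \cite{Oc} Ocneanu introduced biunitary connections, which became a standard tool for building hyperfinite subfactors. A connection is a solution of a finite system of quadratic equations attached to a square of bipartite graphs, or equivalently a symmetric commuting square of finite-dimensional algebras. It produces a subfactor whose index is the squared norm of the horizontal graph. Connections underlie the first constructions of the Haagerup and Asaeda-Haagerup subfactors \cite{AH}, and of the subfactors $AH+1$ and $AH+2$ \cite{AG,Gr}.

The basic existence question is known as the commuting square problem (see \cite{Po}). Which finite graphs carry a connection whose subfactor is irreducible, and which indices arise in this way? This is the finite-dimensional part of Jones's question on the indices of irreducible hyperfinite subfactors \cite{Jo}. The difficulty is that the system has as many equations as unknowns, and its coefficients are in general irrational.

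The known solutions are attached to special graphs. Finite depth subfactors give connections, but their indices are cyclotomic integers \cite{ENO}. Spin and vertex models have integer index; Bisch and Nicoara recently showed that many real Hadamard matrices give the principal graph $A_\infty$ \cite{BN1}. Ocneanu found a connection on $E_{10}$, and Haagerup and Schou found connections on certain star-shaped graphs \cite{Sc}. Bisch and C\'aceres constructed hyperfinite $A_\infty$ subfactors at all finite depth indices in $(4,3+\sqrt5]$ \cite{BC}. Further examples come from infinite graphs or from C$^*$-algebraic methods \cite{Sc,Bi,Ki}. For recent restrictions on commuting square subfactors see \cite{BN2,NP}.

The indices of $AH$, $AH+1$ and $AH+2$ increase in steps of one. There is a simple operation on graphs with the same effect on the squared norm, namely attaching a leaf to every even vertex. Write $\Gamma+n$ for the result of doing this $n$ times. In this paper we show that after this stabilization the commuting square problem has a complete answer.

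First, for \emph{every} finite connected bipartite graph $\Gamma$ and all large $n$, the graph $\Gamma+n$ carries a connection whose subfactor is irreducible with principal graph $A_\infty$ (Theorem \ref{main}). The norm is also the only stable obstruction to joining two different graphs by a connection (Corollary \ref{leighton}).

Second, we find all the indices of commuting square subfactors modulo $\Z$ (Theorem \ref{indices}). By Perron-Frobenius theory such an index is a totally real algebraic integer which is larger than its other conjugates. Conversely, if $\theta$ is any such number, then for all large $n$ there is an irreducible commuting square subfactor of index $\theta+n$. In particular every totally real number field is generated by the index of such a subfactor.

The proof avoids solving the connection equations directly. On the original graph we only ask for isometries in place of unitaries, and this is a linear problem. The leaves then fill the two orthogonal complements. What remains is to complete a square array of projections with prescribed row and column sums. We show that with enough leaves the only obstruction to doing so is again linear, and that it vanishes.

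These are stable results, and we should say what they leave open. We have no useful bound on $n$. We do not solve the commuting square problem for $\Gamma$ itself, and we say nothing about indices close to $4$. Our subfactors have infinite depth, so although the indices $\frac{5+\sqrt{17}}{2}+n$ occur for all large $n$, we do not obtain finite depth successors of $AH+2$.

The paper is organized as follows.

In Section 2 we fix notation for graphs and connections, and state the results of Ocneanu and of Brannan, Chirvasitu and Freslon that we use.

In Section 3 we prove the completion theorem for arrays of projections.

In Section 4 we construct the connection on $\Gamma+n$ and compute the higher relative commutants of its subfactor.

In Section 5 we determine the squared norms of graphs modulo $\Z$, and hence the indices.

\section{Preliminaries}

\subsection{Graphs}
By a graph we mean a finite connected bipartite graph with at least one edge; multiple edges are allowed. An edge $e$ has an even end $s(e)$ and an odd end $r(e)$. Let $G$ be the matrix whose entry $G_{ax}$ counts the edges between the even vertex $a$ and the odd vertex $x$. Then $t=\|\Gamma\|^2$ is the largest eigenvalue of $GG^T$. It is simple, with a positive eigenvector $\mu$. Put
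$$\alpha_e=\frac{(G^T\mu)_{r(e)}}{\mu_{s(e)}} .$$
For each even vertex $a$ and each odd vertex $x$ we have
\begin{equation}\label{weights}
\sum_{s(e)=a}\alpha_e=t,\qquad \sum_{r(e)=x}\alpha_e^{-1}=1 .
\end{equation}

The graph $\Gamma+n$ is obtained by joining each even vertex to $n$ new odd vertices of degree one. We reserve the word \emph{leaf} for these new vertices, and use the same letter for a leaf and for its edge. The odd vertices and the edges of $\Gamma$ are called \emph{old}. Passing to $\Gamma+n$ replaces $GG^T$ by $GG^T+n$. Hence $\|\Gamma+n\|^2=t+n$, the numbers $\alpha_e$ of old edges are unchanged, and $\alpha_\ell=1$ for every leaf $\ell$.

When there is a second graph $\Gamma'$, we write $b,y,f$ for its even vertices, odd vertices and edges, and $G',\mu',t'$ for its data.

\subsection{Connections}

\begin{definition}
A connection from $\Gamma$ to $\Gamma'$ consists of finite-dimensional Hilbert spaces $H_{ab}$ and $H_{xy}$, not all zero, and linear maps
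$$w_{ef}:H_{r(e)r(f)}\to H_{s(e)s(f)},$$
such that the following block matrices are unitary for all $a,y$ and all $x,b$:
\begin{align*}
U_{ay}=[\alpha_f^{-1/2}w_{ef}]&:\ \bigoplus_{s(e)=a}H_{r(e)y}\to\bigoplus_{r(f)=y}H_{as(f)},\\
U_{xb}=[\alpha_e^{-1/2}w_{ef}]&:\ \bigoplus_{s(f)=b}H_{xr(f)}\to\bigoplus_{r(e)=x}H_{s(e)b}.
\end{align*}
\end{definition}

The two \emph{vertical graphs} have $\dim H_{ab}$ edges from $a$ to $b$, and $\dim H_{xy}$ edges from $x$ to $y$. If we take orthonormal bases as vertical edges, the entries of the $U_{ay}$ are the values of a biunitary connection in the usual sense, and the $U_{xb}$ are its renormalizations. Connections can be added by taking direct sums.

Comparing dimensions shows that the matrix $V=(\dim H_{ab})$ is nonzero and satisfies
\begin{equation}\label{intertwine}
GG^TV=VG'G'^T .
\end{equation}
Pairing with $\mu$ and $\mu'$ gives $t=t'$. It also follows that $V\mu'$ and $V^T\mu$ are multiples of $\mu$ and $\mu'$, so the horizontal and vertical graphs have the same Perron-Frobenius weights.

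\subsection{Subfactors and flat functions}
A \emph{commuting square subfactor} is one obtained by iterating the basic construction on a symmetric commuting square of finite-dimensional algebras with connected inclusion graphs. It is hyperfinite, and its index is the squared norm of the horizontal graph \cite{GHJ,JS}.

Let $w$ be a connection from $\Gamma$ to itself. A \emph{loop} is a closed path based at an even vertex. If $\gamma=(e_1,\dots,e_{2k})$ and $\gamma'=(f_1,\dots,f_{2k})$ are loops based at $a$ and $b$, define an operator on $H_{ab}$ by the ordered product
$$w(\gamma,\gamma')=\prod_{i=1}^k(\alpha_{f_{2i-1}}\alpha_{e_{2i}})^{-1/2}\,w_{e_{2i-1}f_{2i-1}}\,w_{e_{2i}f_{2i}}^* .$$
A function $\varphi$ on loops of length $2k$ is \emph{flat} if there is another such function $\varphi'$ with
\begin{equation}\label{flat}
\sum_{\gamma\text{ based at }a}\varphi(\gamma)\,w(\gamma,\gamma')=\varphi'(\gamma')\,1_{H_{ab}}
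\end{equation}
for all $a,b$ and all $\gamma'$ based at $b$.

\begin{theorem}[Ocneanu]\label{compact}
A connection from $\Gamma$ to itself with connected vertical graphs gives a commuting square subfactor $N\subset M$ of index $\|\Gamma\|^2$. Let $N=M_0\subset M=M_1\subset M_2\subset\cdots$ be its Jones tower. Then $N'\cap M_k$ embeds linearly in the space of flat functions on loops of length $2k$.
\end{theorem}

This is the compactness theorem; see \cite[Chapter 11]{EK} and \cite[Chapter 5]{JS}. It is usually stated for strings, so we indicate the translation. Let $A_{m,k}$ be the grid of path algebras, with $A_{0,0}$ the algebra of functions on the even vertices. The theorem says that $N'\cap M_k=A_{1,0}'\cap A_{0,k}$. An element of this algebra is a matrix $(c_{\xi\xi'})$ indexed by pairs of paths of length $k$ with the same endpoints. Its transport along each vertical edge is a matrix of the same kind which does not depend on the edge. Reversing a step in $\xi'$ replaces the adjoint of a block of $U_{ay}$ by the adjoint of a block of $U_{xb}$, or replaces a block of $U_{xb}$ by a block of $U_{ay}$. This changes it by a factor $(\alpha_e/\alpha_f)^{\pm1/2}$. So if $\xi'=(e_1,\dots,e_k)$ and $\gamma$ is $\xi$ followed by the reverse of $\xi'$, then
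$$\varphi(\gamma)=c_{\xi\xi'}\prod_i\alpha_{e_i}^{(-1)^{i+1}/2}$$
satisfies \eqref{flat}.

\subsection{Quantum permutations}
A magic unitary is a square matrix $(u_{ij})$ of projections whose rows and columns sum to $1$. A function $\tau$ on $\{1,\dots,n\}^k$ is \emph{invariant} if
$$\sum_{i_1,\dots,i_k}\tau(i_1,\dots,i_k)\,u_{i_1j_1}\cdots u_{i_kj_k}=\tau(j_1,\dots,j_k)\,1\quad\text{for all }j_1,\dots,j_k.$$
For a noncrossing partition $\pi$ of $k$ points, let $\delta_\pi$ be the indicator function of the tuples which are constant on the blocks of $\pi$. The number of such partitions is the Catalan number $C_k$.

\begin{theorem}\label{qperm}
For $n\geq10$ there is an $n\times n$ magic unitary on a finite-dimensional Hilbert space whose invariant functions, for every $k$, are the linear combinations of the $\delta_\pi$. The restrictions of the $\delta_\pi$ to $\{1,2,3,4\}^k$ are linearly independent.
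\end{theorem}

Indeed, Brannan, Chirvasitu and Freslon showed that for $n\ge10$ the Hopf $*$-algebra of the quantum permutation group $S_n^+$ has a finite-dimensional inner faithful $*$-representation \cite{BCF}. Such a representation has the same invariants as $S_n^+$ \cite{BB}. For $n\geq4$ these invariants have the $\delta_\pi$ as a basis \cite{Ba,BCo}.

\section{Arrays of projections}

In this section $H$ is a nonzero finite-dimensional \emph{real} Hilbert space. Let $\mathsf P(H)$ be the abelian group generated by symbols $[p]$, one for each orthogonal projection on $H$, with the relations
$$[p+q]=[p]+[q]\quad\text{whenever }pq=0 .$$
We write $[E]$ for the class of the projection onto a subspace $E$, and $[v]$ for the class of the line through $v$. Tensoring with the identity of another space preserves the relations.

The next lemma is an algebraic relative of Gleason's theorem. Its proof uses Naimark's dilation, which also appears in work on the Mackey-Gleason problem (see \cite{BW}), and Hurwitz-Radon families of anticommuting matrices.

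\begin{lemma}\label{gleason}
Let $p_i$ and $p'_j$ be finitely many projections on $H$ with $\sum p_i=\sum p'_j$. Then for some $L\geq1$,
$$\sum_i[p_i\otimes1]=\sum_j[p'_j\otimes1]\quad\text{in }\mathsf P(H\otimes\R^L).$$
\end{lemma}

\begin{proof}
We may split all the projections into projections of rank one. Comparing traces, we get unit vectors $v_1,\dots,v_k$ and $v'_1,\dots,v'_k$, and we may assume $k\geq1$. If $X$ and $X'$ are the matrices with these columns, then $XX^T=X'X'^T$. Hence $X'=XO$ for some orthogonal $k\times k$ matrix $O$.

Choose $m$ with $2^m>k$, and put $\epsilon=2^{-m/2}$ and $\kappa=(1-\epsilon^2)^{1/2}$. Let $z_i$ and $z_i'$ be the columns of
$$Z=(1-\epsilon^2X^TX)^{1/2}\quad\text{and}\quad Z'=ZO .$$
The vectors $\epsilon v_i\oplus z_i$ in $H\oplus\R^k$ are orthonormal. The vectors $\epsilon v'_i\oplus z'_i$ are obtained from them by the matrix $O$, so they are an orthonormal basis of the same subspace. In particular $\|z_i\|=\|z_i'\|=\kappa$.

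Let $S$ be a real Hilbert space with $k$ anticommuting symmetric involutions, for example $S=(\R^2)^{\otimes k}$ with the Jordan-Wigner matrices. We get a linear map $c$ from $\R^k$ to the symmetric operators on $S$ such that $c(z)^2=\|z\|^2$. We take $\R^L=\R^{m+1}\otimes S$. The space $H\otimes\R^{m+1}$ is the sum of $m+1$ copies of $H$, and it suffices to prove
\begin{equation}\label{goal}
\sum_i[v_i\otimes S]=\sum_i[v_i'\otimes S]
\end{equation}
with the vectors placed in any one of the copies. Fix that copy, and choose orthonormal vectors $g_1,\dots,g_m$ orthogonal to it.

If $u$ is a unit vector orthogonal to $g_j$, then
$$[u\otimes S]+[g_j\otimes S]=\Big[\frac{u+g_j}{\sqrt2}\otimes S\Big]+\Big[\frac{u-g_j}{\sqrt2}\otimes S\Big].$$
Start with a unit vector $v\in H$ and apply this for $j=1,\dots,m$ in turn. We obtain
\begin{equation}\label{halve}
[v\otimes S]+\sum_{j=1}^m2^{j-1}[g_j\otimes S]=\sum_{h}F_h(v),
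\end{equation}
where
$$F_h(v)=[(\epsilon v+\kappa h)\otimes S]+[(\epsilon v-\kappa h)\otimes S].$$
Here $h$ runs over the unit vectors $\kappa^{-1}\sum_j\pm2^{-(m+1-j)/2}g_j$, taken up to an overall sign. This set does not depend on $v$. So it is enough to show that $\sum_iF_h(v_i)=\sum_iF_h(v_i')$ for each $h$.

For a sign $\sigma$ and a unit vector $\eta\in S$, the map
$$\Phi_{\sigma,\eta}(v\oplus z)=v\otimes\eta+\sigma\,h\otimes c(z)\eta$$
is a linear isometry on $H\oplus\R^k$. Therefore
\begin{equation}\label{samespan}
\sum_i[\Phi_{\sigma,\eta}(\epsilon v_i\oplus z_i)]=\sum_i[\Phi_{\sigma,\eta}(\epsilon v'_i\oplus z'_i)] .
\end{equation}
Now fix $i$ and $\sigma$, and let $\eta$ run over an orthonormal basis of $S$. The vectors $\Phi_{\sigma,\eta}(\epsilon v_i\oplus z_i)$ are orthonormal. Their span is the orthogonal sum
$$\big((\epsilon v_i+\sigma\kappa h)\otimes S_+\big)\oplus\big((\epsilon v_i-\sigma\kappa h)\otimes S_-\big),$$
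where $S_\pm$ are the eigenspaces of $c(z_i)$ for $\pm\kappa$. Adding the classes for the two signs gives $F_h(v_i)$. The same holds for the primed vectors. Thus summing \eqref{samespan} over $\sigma$ and $\eta$ gives $\sum_iF_h(v_i)=\sum_iF_h(v_i')$, and \eqref{goal} follows from \eqref{halve}.
\end{proof}

\begin{lemma}\label{array}
Suppose that $\sum_{i=1}^k[p_i]=\sum_{j=1}^k[p'_j]$ in $\mathsf P(H)$. Then for all large $n$ there is an $n\times n$ array of projections with row sums $p_1,\dots,p_k,1,\dots,1$ and column sums $p'_1,\dots,p'_k,1,\dots,1$.
\end{lemma}

\begin{proof}
In the free abelian group on the projections, the difference of the two sides is a signed sum of defining relations. So there are finite sets $I$ and $J$, and projections $x_\lambda\perp y_\lambda$ for $\lambda\in I\sqcup J$, such that the two lists
\begin{align*}
&(p_i)_i,&&(x_\lambda,y_\lambda)_{\lambda\in I},&&(x_\lambda+y_\lambda)_{\lambda\in J},\\
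&(p'_j)_j,&&(x_\lambda+y_\lambda)_{\lambda\in I},&&(x_\lambda,y_\lambda)_{\lambda\in J}
\end{align*}
agree up to order. Append $1-x_\lambda-y_\lambda$ to both lists for every $\lambda$, and fix a matching between equal terms of the two lists.

Each list is now divided into $n=k+|I|+|J|$ orthogonal families. There are $k$ singletons, and for each $\lambda$ there is a family with sum $1$. Let $q_{ij}$ be the sum of those terms in the $i$th family of the first list which are matched to the $j$th family of the second list. This is the required array. To increase $n$, add copies of $1$ along the diagonal.
\end{proof}

\begin{corollary}\label{complete}
Let $Q_1,\dots,Q_k$ and $Q'_1,\dots,Q'_k$ be projections on $H$ with the same sum, and put $Q_i=Q_i'=0$ for $i>k$. There is an $L\geq1$ such that for all large $n$ there is an $n\times n$ array of projections $q_{ij}$ on $H\otimes\R^L$ with
$$\sum_jq_{ij}=(1-Q_i)\otimes1,\qquad\sum_iq_{ij}=(1-Q'_j)\otimes1 .$$
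The same holds with $L$ replaced by any of its multiples.
\end{corollary}

\begin{proof}
Apply Lemmas \ref{gleason} and \ref{array} to the projections $1-Q_i$ and $1-Q'_j$ with $i,j\le k$.
\end{proof}

\section{The graphs $\Gamma+n$}

\subsection{The cells on the old edges}
Let $\Gamma$ and $\Gamma'$ be graphs with the same squared norm $t$. In this subsection all vertices, edges and degrees refer to $\Gamma$ and $\Gamma'$, and all Hilbert spaces are real.

\begin{lemma}\label{numbers}
There are positive integers $V_{ab}$ and $D$, and real numbers $\psi_{ef}$, with the following properties.
\begin{enumerate}
\item $V_{ab}>D\deg(a)\deg(b)$ and $|\psi_{ef}|<D$.
\item $\displaystyle\sum_{r(e)=x}\alpha_e^{-1}\psi_{ef}=0$ and $\displaystyle\sum_{r(f)=y}\alpha_f^{-1}\psi_{ef}=0$.
\item $\displaystyle\sum_{s(e)=a}\psi_{ef}=\alpha_fV_{as(f)}-(VG')_{ar(f)}$ and $\displaystyle\sum_{s(f)=b}\psi_{ef}=\alpha_eV_{s(e)b}-(G^TV)_{r(e)b}$.
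\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta=t-GG^T$, and let $P$ be the projection onto its kernel $\R\mu$. Let $\Delta^+$ be zero on $\mu$ and the inverse of $\Delta$ on $\mu^\perp$. For a function $v$ on the even vertices, define a function on the edges by
$$(\partial v)_e=\alpha_ev_{s(e)}-(G^Tv)_{r(e)} .$$
Then $\partial\mu=0$, and \eqref{weights} gives
\begin{equation}\label{partial}
\sum_{r(e)=x}\alpha_e^{-1}(\partial v)_e=0,\qquad\sum_{s(e)=a}(\partial v)_e=(\Delta v)_a .
\end{equation}
Define $\Delta'$, $P'$ and $\partial'$ in the same way for $\Gamma'$.

Let $V$ be any real solution of \eqref{intertwine}. Then $\Delta V=V\Delta'$, and hence $PV=VP'$. Put
$$\psi=\partial\,\Delta^+V\,\partial'^{\,T} .$$
Property (2) follows from the first identity in \eqref{partial}. By the second identity, summing the rows of $\psi$ over $s(e)=a$ gives the matrix
$$\Delta\Delta^+V\partial'^{\,T}=V(1-P')\partial'^{\,T}=V\partial'^{\,T}.$$
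Summing the columns over $s(f)=b$ gives
$$\partial\Delta^+V\Delta'=\partial(1-P)V=\partial V .$$
This is property (3).

The matrix $V=\mu\mu'^{\,T}$ is a positive solution of \eqref{intertwine}, and for it $\psi=0$. So it satisfies (1) with a small positive rational number $D$. Since \eqref{intertwine} is a linear system with integer coefficients, its rational solutions are dense in its real solutions. Choose a rational solution which still satisfies (1), and clear denominators.
\end{proof}

Put $H_{ab}=\R^{V_{ab}}$ and $H_{xy}=\R^D$. By (1) we can choose isometries $J_{ef}:\R^D\to H_{s(e)s(f)}$ such that, in each $H_{ab}$, their ranges are mutually orthogonal and span a proper subspace. Set
$$w_{ef}=(1+\psi_{ef}/D)^{1/2}J_{ef}.$$
By (2), \eqref{weights} and the orthogonality of the ranges, the block matrices $U_{ay}$ and $U_{xb}$ are isometries. Let $W_{ay}$ and $W_{xb}$ be the orthogonal complements of their ranges. They are nonzero by (1).

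Call a vector $\xi=(\xi_f)$ in $\bigoplus_{r(f)=y}H_{as(f)}$ \emph{balanced} if $\|\xi_f\|^2=\alpha_f^{-1}$ for all $f$, and $\xi_f\perp\xi_{f'}$ whenever $f\neq f'$ and $s(f)=s(f')$. Balanced vectors in $\bigoplus_{r(e)=x}H_{s(e)b}$ are defined symmetrically.

\begin{lemma}\label{balanced}
After tensoring all the spaces with a suitable $\R^L$, each $W_{ay}$ and each $W_{xb}$ has an orthonormal basis of balanced vectors.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $W=W_{ay}$. Its dimension is $m=(VG')_{ay}-D\deg(a)$. The projection $\Pi=1-U_{ay}U_{ay}^*$ onto $W$ has blocks
\begin{equation}\label{blocks}
\Pi_{ff'}=\delta_{ff'}1-(\alpha_f\alpha_{f'})^{-1/2}\sum_{s(e)=a}w_{ef}w_{ef'}^* .
\end{equation}
By property (3),
$$\Tr\Pi_{ff}=V_{as(f)}-\alpha_f^{-1}\sum_{s(e)=a}(D+\psi_{ef})=\alpha_f^{-1}m .$$
If $f\ne f'$ and $s(f)=s(f')$, then $\Tr\Pi_{ff'}=0$, because $w_{ef'}^*w_{ef}=0$.

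Let $\omega_1,\dots,\omega_m$ be an orthonormal basis of $W$, and regard $\C^m$ as $\R^{2m}$. For a unitary $m\times m$ matrix $Y$ with columns $Y_j$, put
$$\xi^Y=m^{-1/2}\sum_j\omega_j\otimes Y_j\in W\otimes\R^{2m}.$$
The columns are orthonormal in $\R^{2m}$. Hence $\langle(T\otimes1)\xi^Y,\xi^Y\rangle=m^{-1}\Tr(\Pi T)$ for every operator $T$ on $\bigoplus_fH_{as(f)}$. Take for $T$ the identity map between two summands $f,f'$ with $s(f)=s(f')$, including the case $f=f'$. The traces computed above then show that $\xi^Y$ is balanced.

We also have $\langle\xi^Y,\xi^{Y'}\rangle=m^{-1}\operatorname{Re}\Tr(Y^*Y')$. So if $Y$ runs over the $m^2$ Weyl matrices and their multiples by $\sqrt{-1}$, the $\xi^Y$ form an orthonormal basis of $W\otimes\R^{2m}$. Any $L$ divisible by all the numbers $2m$ will therefore do.
\end{proof}

\subsection{The cells on the leaves}
Number the leaves at each even vertex from $1$ to $n$, and call the first four \emph{reserved}.

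\begin{theorem}\label{mix}
Let $\|\Gamma\|=\|\Gamma'\|$. For all large $n$ there is a connection from $\Gamma+n$ to $\Gamma'+n$ with the following properties.
\begin{enumerate}
\item For all $a$ and $b$, the ranges of the $w_{ef}$ with $e,f$ old, $s(e)=a$ and $s(f)=b$ span a proper subspace of $H_{ab}$. In particular $H_{ab}\neq0$.
\item Let $f$ be the $i$th leaf at $b$, with $i\leq4$, and let $s(e)=a$. Then $w_{ef}$ is the identity of $H_{ab}$ if $e$ is the $i$th leaf at $a$, and is zero otherwise.
\item For each old odd vertex $y$ there is a leaf $\ell$ with $H_{\ell y}\ne0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Start with the spaces and maps of Lemma \ref{balanced}, and fix the balanced bases. For each $a$, assign distinct unreserved leaves at $a$ to the basis vectors of all the spaces $W_{ay}$. We use the first available leaves, so that the assignment does not depend on $n$. If the leaf $\ell$ is assigned to $\xi\in W_{ay}$, put
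$$H_{\ell y}=\R,\qquad w_{\ell f}(1)=\alpha_f^{1/2}\xi_f\quad(r(f)=y).$$
All other spaces $H_{\ell y}$ with $y$ old are zero. The new columns of $U_{ay}$ form an orthonormal basis of $W_{ay}$, so $U_{ay}$ is now unitary for every old $y$. In the same way, assign leaves $\ell'$ at $b$ to the basis vectors of the spaces $W_{xb}$. Then $U_{xb}$ becomes unitary for every old $x$.

Now fix $a$ and $b$, and let $\ell$ be a leaf at $a$. Because the basis vectors are balanced, the nonzero vectors $w_{\ell f}(1)$ with $f$ old and $s(f)=b$ are orthonormal in $H_{ab}$. Let $Q_\ell$ be the projection onto their span. For a leaf $\ell'$ at $b$, define $Q'_{\ell'}$ symmetrically. Write $\Pi_{ff}$ for the diagonal block \eqref{blocks} of the projection onto $W_{ar(f)}$. With all sums over edges restricted to old edges, \eqref{weights} gives
$$\sum_\ell Q_\ell=\sum_{s(f)=b}\alpha_f\Pi_{ff}=t\,1-\sum_{s(e)=a}\ \sum_{s(f)=b}w_{ef}w_{ef}^* .$$
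The last expression is symmetric in the two graphs. Hence
$$\sum_\ell Q_\ell=\sum_{\ell'}Q'_{\ell'} .$$

Apply Corollary \ref{complete} to the unreserved leaves, for each of the finitely many pairs $(a,b)$. Tensor all the spaces and maps once more with a common $\R^L$. For all large $n$ we obtain projections $q_{\ell\ell'}$ on $H_{ab}$ with
\begin{equation}\label{sums}
\sum_{\ell'}q_{\ell\ell'}=1-Q_\ell,\qquad\sum_\ell q_{\ell\ell'}=1-Q'_{\ell'} .
\end{equation}
Extend the array to the reserved leaves by a $4\times4$ identity block. Then \eqref{sums} holds for all leaves. Let $H_{\ell\ell'}$ be the range of $q_{\ell\ell'}$, and let $w_{\ell\ell'}$ be its inclusion in $H_{ab}$.

The matrix $U_{\ell b}$ is a single row of isometries into $H_{ab}$. Their range projections sum to $Q_\ell+\sum_{\ell'}q_{\ell\ell'}=1$, so $U_{\ell b}$ is unitary. The same argument applies to $U_{a\ell'}$. After complexifying we have a connection. Properties (1) and (2) hold by construction, and (3) holds because $W_{ay}\neq0$.
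\end{proof}

\begin{corollary}\label{leighton}
For graphs $\Gamma$ and $\Gamma'$, there is a connection from $\Gamma+n$ to $\Gamma'+n$ for all large $n$ if and only if $\|\Gamma\|=\|\Gamma'\|$.
\end{corollary}

\begin{proof}
Combine Theorem \ref{mix} with the remark following \eqref{intertwine}.
\end{proof}

\subsection{The higher relative commutants}

\begin{theorem}\label{main}
Let $\Gamma$ be a finite connected bipartite graph. For all sufficiently large $n$ there is a connection from $\Gamma+n$ to itself, with connected vertical graphs, whose subfactor is irreducible and has principal and dual graphs $A_\infty$. Its index is $\|\Gamma\|^2+n$.
\end{theorem}

\begin{proof}
Take $n\geq10$ large enough for Theorem \ref{mix} with $\Gamma'=\Gamma$. Let $(u_{ij})$ be the magic unitary of Theorem \ref{qperm}, acting on $\C^d$. We use the direct sum of the following connections.
\begin{itemize}
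\item The trivial connection. Here $H_{aa}=H_{xx}=\C$, all other spaces are zero, and $w_{ef}=\delta_{ef}\alpha_e^{1/2}$.
\item A connection $w^a$ for each even vertex $a$. Start with $d$ copies of the trivial connection. For leaves $\ell,\ell'$ at $a$, redefine $H_{\ell\ell'}$ to be the range of $u_{\ell\ell'}$, and $w_{\ell\ell'}$ to be its inclusion in $H_{aa}=\C^d$.
\item The connection $w^{\mathrm{mix}}$ of Theorem \ref{mix}.
\end{itemize}

The even vertical graph is connected by Theorem \ref{mix}(1). In the odd vertical graph, the trivial connection joins the two copies of each vertex. The connection $w^a$ links all the leaves at $a$, since otherwise $(u_{ij})$ would have a nonconstant invariant function of one variable. By Theorem \ref{mix}(2) and (3), the leaves at different even vertices are linked to each other, and each old vertex is linked to a leaf. So Theorem \ref{compact} gives a subfactor $N\subset M$ of index $\|\Gamma\|^2+n$.

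Let $\varphi$ be a flat function on loops of length $2k$. Then \eqref{flat} holds for each summand, with the same $\varphi'$. The trivial summand gives $\varphi'=\varphi$.

For $w^a$, the operator $w(\gamma,\gamma')$ vanishes unless $\gamma$ and $\gamma'$ differ only in which leaves at $a$ they visit. In that case it is the product of the corresponding entries $u_{\ell\ell'}$. So if we fix a loop and vary only the leaves at $a$ which it visits, then $\varphi$ is an invariant function of these leaves. By Theorem \ref{qperm}, this function vanishes if it vanishes on the reserved leaves. Applying this to one even vertex at a time, we get the following, for each $j\geq0$.
\begin{itemize}
\item[$(*)$] If $\varphi$ vanishes on the loops which make $j$ visits to old odd vertices and use only reserved leaves, then it vanishes on all loops which make $j$ such visits.
\end{itemize}

Fix an even vertex $a$, and suppose that $\varphi$ vanishes on the loops at $a$ which use no old edges. We show by induction on $j$ that $\varphi$ vanishes on all loops which make $j$ visits to old odd vertices. By $(*)$ it suffices to consider such a loop $\gamma'$ which uses only reserved leaves. Let $b$ be its base vertex, and consider \eqref{flat} for $w^{\mathrm{mix}}$ on $H_{ab}$.

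Suppose that $w(\gamma,\gamma')\ne0$. By Theorem \ref{mix}(2), wherever $\gamma'$ visits a reserved leaf, $\gamma$ visits the reserved leaf with the same number, and the corresponding factor of $w(\gamma,\gamma')$ is the identity.

If $j=0$, then $\gamma$ uses no old edges, so the left side of \eqref{flat} is zero. If $j>0$, then by induction the only loops $\gamma$ which contribute are those visiting old odd vertices at exactly the same $j$ positions as $\gamma'$. For each of them, $w(\gamma,\gamma')$ is a product of identities, followed by some $w_{ef}$ with $e,f$ old, $s(e)=a$ and $s(f)=b$, followed by further factors. By Theorem \ref{mix}(1), the left side of \eqref{flat} is then not surjective. In both cases $\varphi(\gamma')=0$, and this completes the induction.

Thus a flat function is determined by its restriction to the loops at $a$ which use no old edges. This restriction is an invariant function on $\{1,\dots,n\}^k$. By Theorems \ref{compact} and \ref{qperm},
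$$\dim(N'\cap M_k)\leq C_k .$$
The index is greater than $4$, so the Jones projections generate a subalgebra of $N'\cap M_k$ of dimension $C_k$. Therefore the standard invariant is Temperley-Lieb, and both graphs are $A_\infty$. In particular $N'\cap M=\C$.
\end{proof}

\section{The indices of commuting square subfactors}

Every totally real algebraic integer is an eigenvalue of a graph \cite{Es}, and even of a tree \cite{Sa}. We need the \emph{largest} eigenvalue, but we are allowed to add an integer. As in Salez's proof, we work with a set of numbers closed under addition and a fractional linear map. The new point is to keep the eigenvector positive.

Throughout this section, $\theta\in\R$ is a totally real algebraic integer whose other conjugates are all smaller than $\theta$. Let $\Sigma$ be the smallest subset of $K=\Q(\theta)$ which contains $\Z$, is closed under addition, and contains $1/(\theta-s)$ whenever it contains $s$ and $s<\theta$.

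\begin{lemma}\label{lattice}
There is a positive integer $c$ with $c\,\Z[\theta]\subset\Sigma$.
\end{lemma}

\begin{proof}
Embed $K$ in $\R^{[K:\Q]}$ using its real embeddings $\sigma$. Suppose that a linear functional $\sum_\sigma\lambda_\sigma\sigma$ is nonnegative on $\Sigma$.

Let $\rho<\theta$ be a real number which is not a conjugate of $\theta$, and choose an integer $k$ with $\rho+k>0$. For large integers $m$, the number
$$s_m=-k+\frac{\lfloor(\rho+k)m\rfloor}{\theta+m}$$
lies in $\Sigma$, and $\sigma(s_m)\to\rho$ for every $\sigma$. So $1/(\theta-s_m)\in\Sigma$ for large $m$, and in the limit
$$\sum_\sigma\frac{\lambda_\sigma}{\sigma(\theta)-\rho}\geq0 .$$
If $\sigma$ is not the identity, then $\sigma(\theta)<\theta$, so $\rho$ can approach $\sigma(\theta)$ from either side. This forces $\lambda_\sigma=0$. Since $\pm1\in\Sigma$, the remaining coefficient is zero as well.

Hence the convex cone generated by $\Sigma$ is the whole space. By Carath\'eodory's theorem, each element of $K$ is a nonnegative combination of linearly independent elements of $\Sigma$, and the coefficients are then rational. So each of the numbers $\pm\theta^i$, for $0\le i<[K:\Q]$, has a positive integer multiple in $\Sigma$. Take a common multiple.
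\end{proof}

\begin{lemma}\label{theta}
We have $\theta\in\Sigma$.
\end{lemma}

\begin{proof}
Choose an integer $m$ with $z=\theta+m>2$. Put $s_0=0$ and $s_{k+1}=1/(z-s_k)$. By induction $0\leq s_k<1$ and $s_k\in\Sigma$. We have $s_k=P_{k-1}/P_k$, where $P_k\in\Z[\theta]$ is defined for all $k\in\Z$ by
$$P_{-1}=0,\qquad P_0=1,\qquad P_{k+1}=zP_k-P_{k-1} .$$
Note that $P_{-2}=-1$ and $P_{-3}=-z$.

Let $c$ be as in Lemma \ref{lattice}. The recursion is reversible and the ring $\Z[\theta]/c\,\Z[\theta]$ is finite, so the sequence is periodic modulo $c$. Hence there is a $k\geq1$ with
$$-P_k\equiv1,\qquad-P_{k-1}\equiv z\pmod{c\,\Z[\theta]} .$$
Let $\nu$ be the norm of $-P_k$. It is a nonzero integer congruent to $1$ modulo $c$. The element $\nu/(-P_k)$ lies in $\Z[\theta]$, and is also congruent to $1$. Therefore $\nu^2s_k\in z+c\,\Z[\theta]$. Since $\nu^2s_k\in\Sigma$ and $c\,\Z[\theta]\subset\Sigma$, we get $z\in\Sigma$, and so $\theta=z-m\in\Sigma$.
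\end{proof}

\begin{lemma}\label{tree}
There is a finite tree $\Gamma$ with $\|\Gamma\|^2-\theta\in\Z$.
\end{lemma}

\begin{proof}
Consider a finite tree with root $o$, and a matrix $T$ which is its adjacency matrix plus a diagonal integer matrix. Say that $T$ \emph{realizes} $s$ if there is a positive vector $\mu$ with
$$\mu_o=1,\qquad(T\mu)_o=s,\qquad(T\mu)_a=\theta\mu_a\quad(a\neq o).$$
Integers are realized on a single vertex. Sums are realized by identifying two roots and adding their diagonal entries. Suppose that $s<\theta$ is realized. Multiply $\mu$ by $1/(\theta-s)$, and join the old root to a new root with diagonal entry $0$ and weight $1$. This realizes $1/(\theta-s)$.

So every element of $\Sigma$ is realized. By Lemma \ref{theta} there is such a matrix $T$ with a positive eigenvector for $\theta$. Thus $\theta$ is its largest eigenvalue.

Take the vertices of this tree as even vertices, and subdivide each edge by an odd vertex. Choose an integer $m$ so large that all the numbers $T_{aa}-\deg(a)+m$ are positive, and attach that many pendant odd vertices at each $a$. The resulting tree $\Gamma$ has $GG^T=T+m$, so $\|\Gamma\|^2=\theta+m$.
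\end{proof}

\begin{theorem}\label{indices}
For a real number $\theta$ the following are equivalent.
\begin{enumerate}
\item For some integer $n$, the number $\theta+n$ is the index of a commuting square subfactor.
\item The number $\theta$ is a totally real algebraic integer, and its other conjugates are all smaller than $\theta$.
\item For all sufficiently large integers $n$, there is an irreducible commuting square subfactor with index $\theta+n$ and with principal and dual graphs $A_\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
If (1) holds, then $\theta+n$ is the largest eigenvalue of a symmetric integer matrix $GG^T$. Its conjugates are eigenvalues of the same matrix, which gives (2). If (2) holds, apply Theorem \ref{main} to the tree of Lemma \ref{tree} to get (3). Clearly (3) implies (1).
\end{proof}

\begin{corollary}
Every totally real number field $K\subset\R$ is generated over $\Q$ by the index of an irreducible commuting square subfactor with principal graph $A_\infty$.
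\end{corollary}

\begin{proof}
The ring of integers of $K$ is a lattice in $\R^{[K:\Q]}$. So it meets the open cone on which the coordinate of the given embedding is strictly larger than all the others. An element $\theta$ of this cone is moved by every other embedding, so it generates $K$. It satisfies condition (2) of Theorem \ref{indices}.
\end{proof}

\end{document}
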